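\documentclass[onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,cite}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\ff}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bU}{\boldsymbol{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A superpolynomial lower bound on the field size of maximally recoverable codes with two local groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
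\maketitle

\begin{abstract}
Maximally recoverable local reconstruction codes correct every erasure pattern that their layout of local and global parities permits. For general parameters, the known constructions of length $n$ use fields of size exponential in $n$. The known lower bound for $g$ local groups, due to Gopi, Guruswami and Yekhanin, never exceeds $n^{g-1}$, and it leaves open whether linear size is enough for two groups. We show that not even polynomial size is enough. For every fixed $g\geq2$ and in every characteristic, the field must have size $n^{\omega(1)}$ when the numbers of local parities per group and of global parities lie between $\ln n$ and a third of the group length.

The same argument gives a superpolynomial bound for bi-uniform matroids, and for convolutional codes with a maximum distance profile of length one.
\end{abstract}

\section{Introduction}
A local reconstruction code (LRC) divides its coordinates into groups and gives each group a few parity checks of its own, so that light losses can be repaired within a group. Further checks on all coordinates deal with heavier losses. The best such codes, called maximally recoverable (MR) or partial MDS codes \cite{BHH,GHJY}, correct every erasure pattern that this layout allows. They exist over all sufficiently large fields, and a central question is how large the field has to be. We first recall the definitions and the facts that we need.

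\begin{definition}
Let $n=gr$, $a<r$ and $h\leq g(r-a)$. An $(n,r,h,a)$ LRC over $\ff_q$ is a linear code with a parity check matrix
\[
\begin{pmatrix}H_1&&\\&\ddots&\\&&H_g\\H_1'&\cdots&H_g'\end{pmatrix},
\]
where $H_i$ is $a\times r$ and $H_i'$ is $h\times r$. The $g$ blocks of columns are the \emph{local groups}. The code is MR if any $ga+h$ columns that include at least $a$ from each group are linearly independent.
\end{definition}

\begin{theorem}[\cite{GGY}]\label{thm:ggy}
Fix $h\geq2$ and $a$. An MR $(n,r,h,a)$ LRC over $\ff_q$ with $g\geq 2$ groups has $q=\Omega_{h,a}(nr^{\alpha})$, where $\alpha=\min\{a,h-2\lceil h/g\rceil\}/\lceil h/g\rceil$.
\end{theorem}

The exponent $\alpha$ is at most $g-2$, however many parities the code has. The authors of \cite{GGY} single out $g=2$ as a case in which it is unknown whether fields of linear size suffice. The following structure describes the interaction of two groups.

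\begin{definition}\label{def:conf}
An \emph{$(m,a,d)$-configuration} over $\ff_q$ consists of $m+a$ \emph{outer} vectors in $\ff_q^a\oplus\ff_q^d$ and $m+d$ \emph{inner} vectors in $0\oplus\ff_q^d$, such that any $a+d$ of the vectors, at most $d$ of them inner, are linearly independent.
\end{definition}

Such a configuration represents a bi-uniform matroid \cite{BPWX}, the kind of matroid behind two-level hierarchical secret sharing \cite{Tassa}. Factoring out an outer vector lowers $a$ by one, and factoring out an inner vector lowers $d$ by one. Deleting one vector of each kind lowers $m$ by one.

We use two standard results on finite subsets of an abelian group; see \cite[Chapters 2 and 6]{TV}. The \emph{energy} $\mathcal{E}(X,Y)$ is the number of solutions of $x+y=x'+y'$ with $x,x'\in X$ and $y,y'\in Y$. By the Cauchy--Schwarz inequality, $\mathcal{E}(X,Y)^2\leq\mathcal{E}(X,X)\mathcal{E}(Y,Y)$.

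\begin{theorem}[Pl\"unnecke--Ruzsa]\label{thm:pr}
If $|A+A|\leq K|A|$, then $|sA-tA|\leq K^{s+t}|A|$ for all integers $s,t\geq0$, where $sA$ is the $s$-fold sumset.
\end{theorem}

\begin{theorem}[Balog--Szemer\'edi--Gowers]\label{thm:bsg}
If $K\geq2$ and $\mathcal{E}(X,X)\geq|X|^3/K$, then some $X'\subset X$ satisfies $|X'|\geq K^{-O(1)}|X|$ and $|X'+X'|\leq K^{O(1)}|X|$, with absolute implied constants.
\end{theorem}

An \emph{arc} in a $D$-dimensional space $V$ is a set $B$ of vectors, called its points, any $D$ of which are independent. For a set or tuple $T$ of points, $\spn{T}$ is its span and $\pi_T\colon V\to V/\spn{T}$ is the quotient map. We likewise write $\pi_L$ for a subspace $L$. The \emph{weight} $\wt(v)$ of $v\in V$ is the least number of points whose span contains $v$. Finally, $\log$, the entropy $\HH$ and the mutual information $\II$ are taken to base $q$, while $\ln$ is the natural logarithm.

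\subsection{Related work}
The constructions in \cite{CMST,GG} use skew polynomials and have an exponent that grows with $h$; see Table~\ref{tab:comp}. Theorem~\ref{thm:ggy} remains the lower bound reported in the recent survey \cite{BG}. To our knowledge, no superpolynomial bound is known for any fixed number of groups.

The proof of Theorem~\ref{thm:ggy} eliminates the local checks, so that each choice of columns in a group leaves a subspace of a common space. The second moment method then shows that a random hyperplane contains one such subspace from every group. Chen \cite{Chen} carried this argument over to block triangular matrices, in a bound of $\Omega_L(n^{L-1})$ for convolutional codes with a maximum distance profile (MDP) of length $L$. That adaptation was our starting point. The matrix for $L=1$ is exactly a configuration in the sense of Definition~\ref{def:conf}, but there the bound is trivial. The known constructions for $L=1$ have an exponent that grows with the degree \cite{Chen,DLSS}.

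We keep the elimination and the second moment computation, but draw the random vector from an approximate subgroup instead of the whole space. Several other ideas are borrowed. Obtaining small doubling from three small projections is a standard step in sum-product theory \cite{BKT,Bourgain}. Passing to an expanding subset by maximizing a potential follows Koml\'os and Szemer\'edi \cite{KS}, and Austin \cite{Austin} has a related entropic decomposition. We also use the proof of the leftover hash lemma \cite{ILL} and entropy estimates in the style of \cite{Tao}.

\begin{table}[!t]
\renewcommand{\arraystretch}{1.3}
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Field size & Type of bound & Parameters & Reference\\
\hline\hline
$O(\max\{g,r\})^{\min\{h,r-a\}}$ & upper & all & \cite{CMST,GG}\\
\hline
$\Omega(n^{1+\alpha})$ with $\alpha\leq g-2$ & lower & $a,h$ fixed & \cite{GGY}\\
\hline
$n^{\omega(1)}$ & lower & $\ln n\leq a,h\leq r/3$ & Corollary~\ref{cor:lrc}\\
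\hline
\end{tabular}
\caption{Bounds on the field size of MR LRCs with a fixed number $g\geq2$ of local groups.}
\label{tab:comp}
\end{table}

\subsection{Our results}
We prove that for every $C$ there is an $E$ such that, for large $m$,
\[
\min\{a,d\}\geq(\ln\ln m)^E\quad\Longrightarrow\quad q>m^C
\]
for every $(m,a,d)$-configuration over $\ff_q$. Hence MR LRCs with two local groups do not in general exist over fields of polynomial size. The same holds for every larger fixed number of groups, and for MDP convolutional codes with $L=1$.

The result is qualitative. It needs $a$ and $d$ to grow, although very slowly, and it remains far below the exponential upper bounds.

\section{The bound}\label{sec:bound}
The inner vectors alone force a linear field size.

\begin{proposition}
An $(m,a,d)$-configuration over $\ff_q$ with $d\geq2$ has $q\geq m+1$.
\end{proposition}
\begin{proof}
Factoring out $d-2$ inner vectors leaves $m+2$ pairwise independent vectors in a plane.
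\end{proof}

To go further, we argue as follows. The outer vectors define an MDS code, each word of which has a syndrome in the span of the inner vectors. The syndrome of a light word must have nearly full weight with respect to the inner vectors. If $q$ is only polynomial in $m$, the second moment method shows that a random vector has noticeably smaller weight. This is not yet a contradiction, since the syndromes may all be atypical. For instance, they may lie in a coset of a subspace over a subfield.

We therefore study small sets that contain many of these syndromes, which we call traps. Traps in many quotients of a space combine into a trap in the space itself. Either this trap is smaller than expected, or it is an approximate subgroup. In the second case we run the second moment method inside it, and the differences of syndromes are confined to a much smaller trap. Repeating this eventually produces an empty trap.

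Until the end of Lemma~\ref{le:iterate}, and throughout Section~\ref{sec:structure} and the appendix, we fix $0<\eps\leq1/2$ and take $q$ sufficiently large. \emph{All implied constants, and all constants named $c$ or $C$, depend only on $\eps$.} Put
\[
\ell=\ln\ln q,\qquad N_0=\lceil100/\eps\rceil,
\]
and let $\cQ$ be the set of fractions in $[0,1]$ with denominator at most $N_0$. The next statement, proved in Section~\ref{sec:structure}, is the main tool.

\begin{proposition}\label{prop:structure}
There are $c,C>0$ with the following property. Let $B$ be an arc of at least $q^\eps$ points in a space $V$ of dimension $D=2j\leq\sqrt{\ln q}$, with $j$ even, and let $1\leq\kappa\leq cD$. Let $A\subset V$ satisfy $|A|=q^{\beta D}$ and $|A+A|\leq q^\kappa|A|$. Suppose that
\begin{equation}\label{eq:good}
|(A-A)\cap\spn{R}|\geq q^{\beta j-\kappa}
\end{equation}
for at least a $q^{-\kappa}$ fraction of the $j$-subsets $R\subset B$. Then:
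\begin{enumerate}
\item $\dist(\beta,\cQ)\leq C\kappa/D$.
\item If $\kappa\leq cD/\ell$, there are a set $\Omega\subset V$ with $|\Omega|\leq q^{-cD/\ell}|A|$ and an integer $M\leq q^{C\kappa}$ such that any sequence of $M$ elements of $A$ has two terms whose difference lies in $\Omega$ or has weight at most $(1-\eps/20)D$.
\end{enumerate}
\end{proposition}

Consider an $(n-d,d,d)$-configuration with $n=\lceil2q^\eps\rceil$ and $d\leq\sqrt{\ln q}$. It has $n$ outer vectors $o_1,\ldots,o_n$ and $n$ inner vectors. Let $V_0=0\oplus\ff_q^d$ and
\[
\cC=\Big\{u\in\ff_q^n:\sum_iu_io_i\in V_0\Big\}.
\]
Any $d$ outer vectors are independent modulo $V_0$. Thus every nonzero word of $\cC$ has Hamming weight at least $d+1$, and exactly $q^s$ words are supported within any given $d+s$ positions. For $\sigma\geq1$, let $\cC_\sigma$ be the set of nonzero words of Hamming weight at most $d+\sigma$. Since $q$ is large,
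\begin{equation}\label{eq:count}
n^d\leq|\cC_\sigma|\leq n^dq^{2\sigma}\qquad(1\leq\sigma\leq d).
\end{equation}

A \emph{quotient} of dimension $D$ is a space $V=V_0/\spn{R_0}$, where $R_0$ is a set of $d-D$ inner vectors. The other inner vectors form an arc of at least $q^\eps$ points in $V$. The \emph{syndrome} of $u\in\cC$ in $V$ is the image of $\sum_iu_io_i$. We have
\begin{equation}\label{eq:deep}
u\in\cC_\sigma\quad\Longrightarrow\quad\text{the syndrome of $u$ in $V$ has weight greater than }D-\sigma,
\end{equation}
for otherwise at most $d+\sigma$ outer vectors and at most $d-\sigma$ inner vectors would be dependent.

\begin{definition}
A subset of a quotient is a \emph{$\sigma$-trap} if it contains the syndromes of at least $n^dq^{-\sigma}$ words of $\cC_\sigma$.
\end{definition}

A trap is nonempty, and a $\sigma$-trap is a $\sigma'$-trap for every $\sigma'\geq\sigma$. By \eqref{eq:count}, the whole quotient is a $1$-trap.

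\begin{lemma}\label{le:step}
There are $c>0$ and $C\geq1$ with the following property. Let $V$ be a quotient of dimension $D=2j$, with $j$ even and with arc $B$. Let $1\leq\sigma\leq\kappa\leq cD$ and $\beta\in\mathbb{R}$. Suppose that $V/\spn{R}$ has a $\sigma$-trap of size at most $q^{\beta j}$ for at least a $1/q$ fraction of the $j$-subsets $R\subset B$. Then at least one of the following holds.
\begin{enumerate}
\item $V$ has a $C\sigma$-trap of size at most $q^{\beta D-\kappa}$.
\item $\dist(\beta,\cQ)\leq C\kappa/D$, and if $\kappa\leq cD/\ell$, then $V$ has a $C\kappa$-trap of size at most $q^{(\beta-c/\ell)D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: three small projections.} Let $\Omega_R$ be the given trap, or the empty set if there is none. For $x\in V$, let $p(x)=\Pr[\pi_Rx\in\Omega_R]$ for a uniform $R$, and let $\mu(x)$ be the number of words of $\cC_\sigma$ with syndrome $x$. Then $\sum_x\mu(x)p(x)\geq n^dq^{-\sigma-1}$. By \eqref{eq:count}, the points $x$ with
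\[
p(x)\geq p_0:=q^{-3\sigma-1}/2
\]
account for at least $n^dq^{-\sigma-1}/2$ words. Divide those with $\mu(x)>0$ into at most $q$ classes, on each of which $\mu$ is constant up to a factor of two. Let $X_0$ be the class with the most words. Every subset of $X_0$ of relative size at least $q^{-s}$, where $s\geq 0$, is then an $O(\sigma+s)$-trap.

Choose $R_1,R_2,R_3$ independently and uniformly, and let
\[
X=\{x\in X_0:\pi_{R_i}x\in\Omega_{R_i}\text{ for }i=1,2,3\}.
\]
Then $\E|X|\geq p_0^3|X_0|$. Two of the $R_i$ share $t$ or more points with probability at most $3(j^2/|B|)^t\leq3q^{-\eps t/2}$, which is below $p_0^3/2$ for a suitable $t=O(\sigma)$. So we can fix the $R_i$ with pairwise intersections of size $O(\sigma)$ and with $|X|\geq p_0^3|X_0|/2$. Then $X$ is an $O(\sigma)$-trap. If $|X|\leq q^{\beta D-\kappa}$, the first alternative holds.

Assume otherwise, and make the $R_i$ disjoint by replacing $O(\sigma)$ of their points. Replacing one point multiplies $|\pi_{R_i}X|$ by at most $q$. Thus, for some $Q=q^{\beta j+O(\sigma)}$,
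\[
|\pi_{R_i}X|\leq Q\quad(i=1,2,3),\qquad|X|\geq q^{-O(\kappa)}Q^2.
\]

\emph{Step 2: small doubling.} Decompose each $x\in X$ according to $V=\spn{R_1}\oplus\spn{R_2}$. Each component takes at most $Q$ values, and $\pi_{R_3}$ is injective on both summands. Discard the elements whose first component occurs fewer than $|X|/(2Q)$ times. At least half of $X$ remains. Let $Y_1$ and $Y_2$ be the images under $\pi_{R_3}$ of the remaining first and second components. At least $|X|/2$ pairs in $Y_1\times Y_2$ have their sum in $\pi_{R_3}X$, so
\[
\mathcal{E}(Y_1,Y_2)\geq|X|^2/(4Q)\geq q^{-O(\kappa)}Q^3.
\]
Since $\mathcal{E}(Y_2,Y_2)\leq Q^3$, also $\mathcal{E}(Y_1,Y_1)\geq q^{-O(\kappa)}Q^3$. Theorem~\ref{thm:bsg} gives $Y\subset Y_1$ with $|Y|\geq q^{-O(\kappa)}Q$ and $|Y+Y|\leq q^{O(\kappa)}Q$. Keep the elements whose first component maps into $Y$. There are at least $q^{-O(\kappa)}Q^2$ of them, so we may repeat the argument for the second component. The result is a set $A\subset X$ with
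\[
q^{-O(\kappa)}Q^2\leq|A|\leq Q^2,\qquad|A+A|\leq q^{O(\kappa)}Q^2.
\]
In particular, $A$ is an $O(\kappa)$-trap and $\log|A|=\beta D+O(\kappa)$.

Every $x\in A$ has $p(x)\geq p_0$. So for at least a $p_0/2$ fraction of all $R$, at least $p_0|A|/2$ elements of $A$ map into $\Omega_R$. For such $R$, some coset of $\spn{R}$ contains $q^{\beta j-O(\kappa)}$ elements of $A$. If $c$ is small, Proposition~\ref{prop:structure} therefore applies to $A$, with $O(\kappa)$ in place of $\kappa$. Its first part gives $\dist(\beta,\cQ)=O(\kappa/D)$.

\emph{Step 3: a smaller trap.} Suppose that $\kappa\leq cD/\ell$, and take $\Omega$ and $M$ from the second part of the proposition. If $c$ is small, then $|\Omega|\leq q^{(\beta-c/\ell)D}$. It remains to show that $\Omega$ is an $O(\kappa)$-trap.

Choose an integer $\sigma_1=O(\kappa)$ for which $A$ is a $\sigma_1$-trap, and an integer $s=O(\kappa)$ with $n^s\geq2Mq^{\sigma_1}$. For small $c$ we have $s+2\sigma_1\leq\eps D/20$. To each word of $\cC_{\sigma_1}$ with syndrome in $A$, assign a \emph{core} consisting of $d-s$ positions of its support. The cores assigned to fewer than $M$ words account for at most $Mn^{d-s}\leq n^dq^{-\sigma_1}/2$ words. No core is assigned to more than $n^{s+\sigma_1}q^{\sigma_1}$ words. Hence at least $n^dq^{-O(\kappa)}$ cores are assigned to $M$ or more words.

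For each such core, the proposition gives two distinct words $u,u'$ with that core whose syndromes differ by an element of $\Omega$ or by a vector of weight at most $(1-\eps/20)D$. The union of their supports has at most $d+s+2\sigma_1$ positions, so $e=u-u'$ belongs to $\cC_{s+2\sigma_1}$. By \eqref{eq:deep}, the syndrome of $e$ lies in $\Omega$.

Since $e$ has at least $d+1$ nonzero positions, at most $s+2\sigma_1$ positions of the core lie outside its support. So one word $e$ arises from at most $2^{2d}(n+1)^{s+2\sigma_1}\leq q^{O(\kappa)}$ cores. We obtain $n^dq^{-O(\kappa)}$ distinct words, as required.
\end{proof}

We now iterate. The first alternative makes steady progress as long as $\beta$ stays away from $\cQ$, and the two alternatives together carry $\beta$ across a point of $\cQ$.

\begin{lemma}\label{le:iterate}
There is a constant $E_0$ such that, for large $q$, no $(n-d,d,d)$-configuration over $\ff_q$ exists with $n=\lceil2q^\eps\rceil$ and $d=\lfloor\ell^{E_0}\rfloor$.
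\end{lemma}

\begin{proof}
Suppose that one exists. Let $D\geq2$ be a power of two and let $\tau\geq1/D$. Say that $(D,\tau,\beta)$ \emph{occurs} if at least a $D^{-2}$ fraction of the $D$-dimensional quotients have a $\tau D$-trap of size at most $q^{\beta D}$. This property is preserved when $\tau$ or $\beta$ is increased, and it fails when $\beta<0$. We check at the end that all dimensions used below are at most $d$.

Suppose that $(D,\tau,\beta)$ occurs. By averaging, at least a $D^{-2}/2$ fraction of the $2D$-dimensional quotients have such traps in at least a $D^{-2}/2\geq1/q$ fraction of their own $D$-dimensional quotients. Let $c,C$ be as in Lemma~\ref{le:step}, put $t=c/\ell$, and let $\tau\leq\eta\leq c$. Apply that lemma with $\sigma=\tau D$ and $\kappa=2\eta D$. At least half of these quotients satisfy the same alternative, which gives two rules.
\begin{itemize}
\item[(a)] If $\dist(\beta,\cQ)>C\eta$, then $(2D,C\tau,\beta-\eta)$ occurs.
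\item[(b)] If $\eta\leq t$, then $(2D,C\tau,\beta-\eta)$ or $(2D,C\eta,\beta-t)$ occurs.
\end{itemize}

Write $\cQ=\{0=\rho_0<\cdots<\rho_J=1\}$ and put $c_1=\min\{c,1/(2C)\}$. Let $i\geq1$ and $0<\lambda,\lambda'\leq t$. Starting from $\beta=\rho_i-\lambda$, apply (a) repeatedly with $\eta=c_1\dist(\beta,\cQ)$. Each step multiplies $\rho_i-\beta$ by $1+c_1$ until $\beta$ passes the midpoint of $[\rho_{i-1},\rho_i]$. Each later step multiplies $\beta-\rho_{i-1}$ by $1-c_1$. So $\beta\leq\rho_{i-1}+\lambda'$ after $O(\ln(1/(\lambda\lambda')))$ steps, and until then $\dist(\beta,\cQ)\geq\min\{\lambda,\lambda'\}$. Thus there is a constant $E_1>0$ for which the following holds.
\begin{itemize}
\item[(c)] If $(D,\tau,\rho_i-\lambda)$ occurs and $\tau':=\tau(\lambda\lambda')^{-E_1}\leq c_1\min\{\lambda,\lambda'\}$, then $(D',\tau',\rho_{i-1}+\lambda')$ occurs for some $D'\leq D(\lambda\lambda')^{-E_1}$.
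\end{itemize}

Put $E_2=2E_1+3$, $\lambda_i=t^{(2E_2)^{i+1}}$ and $\tau_i=\lambda_i^{E_2}$. We claim that for $i=J,J-1,\ldots,0$ some triple $(D_i,\tau_i,\rho_i+\lambda_i)$ occurs. For $i=J$, take the least power of two $D_J\geq1/\tau_J$ and use the whole quotient as a trap. Given the claim for $i$, rule (b) with $\eta=2\lambda_i$ shows that one of
\begin{equation}\label{eq:two}
(2D_i,\,C\tau_i,\,\rho_i-\lambda_i),\qquad(2D_i,\,2C\lambda_i,\,\rho_i-t/2)
\end{equation}
occurs. Let $i\geq1$. In the first case, apply (c) with $\lambda=\lambda_i$ and $\lambda'=\lambda_{i-1}$. Here
\[
\tau'\leq C\lambda_i^3\leq\min\{c_1\lambda_i,\tau_{i-1}\}.
\]
In the second case, apply (c) with $\lambda=\lambda'=\lambda_{i-1}\leq t/2$. Here
\[
\tau'=2C\lambda_{i-1}^{2E_2-2E_1}\leq\tau_{i-1}\leq c_1\lambda_{i-1}.
\]
Either way the claim follows for $i-1$.

For $i=0$, both triples in \eqref{eq:two} have a negative last entry, a contradiction. Every dimension used is at most $t^{-O(1)}$, with an implied constant independent of $E_0$. So all of them are at most $d$ if $E_0$ is large enough.
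\end{proof}

\begin{theorem}\label{thm:main}
For every $C\geq1$ there are $E$ and $m_0$ such that the following holds. If an $(m,a,d)$-configuration exists over $\ff_q$, where $m\geq m_0$ and $\min\{a,d\}\geq(\ln\ln m)^E$, then $q>m^C$.
\end{theorem}

\begin{proof}
Suppose that $q\leq m^C$. After extending the field we may assume that $m^C\leq q\leq m^{2C}$. Take $\eps=1/(4C)$ and $E=2E_0$. For large $m$ we have $\lceil2q^\eps\rceil\leq m$ and $\ell^{E_0}\leq(\ln\ln m)^E$. Factoring out and deleting vectors then yields a configuration forbidden by Lemma~\ref{le:iterate}.
\end{proof}

\begin{corollary}\label{cor:lrc}
Let $C,E,m_0$ be as in Theorem~\ref{thm:main}. An MR $(n,r,h,a)$ LRC over $\ff_q$ with at least two groups, $m=r-a-h\geq m_0$ and $\min\{a,h\}\geq(\ln\ln m)^E$ has $q>m^C$. In particular, if $g\geq2$ is fixed and $\ln n\leq a,h\leq r/3$, then $q=n^{\omega(1)}$.
\end{corollary}

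\begin{proof}
Factor out $a$ columns from each group except the first, which leaves a space of dimension $a+h$. The vectors that vanish on the local checks of the first group give a subspace of dimension $h$, and it contains the other $r-a$ columns of the second group. Take these as inner vectors, and take $r-h$ columns of the first group as outer vectors. The MR property makes them an $(m,a,h)$-configuration.
\end{proof}

An $(n,k)$ convolutional code with generator matrix $G_0+G_1z+\cdots$ and an MDP of length at least one has the following property \cite[Theorem 2.4]{GRS}. Any $2k$ columns of $\left(\begin{smallmatrix}G_0&G_1\\0&G_0\end{smallmatrix}\right)$, at most $k$ of them from the first block, are independent. These columns thus form an $(n-k,k,k)$-configuration.

\begin{corollary}
MDP convolutional codes of length $n$, dimension $k$ with $\ln n\leq k\leq n-\sqrt n$, and maximum profile length $L\geq1$ require fields of size $n^{\omega(1)}$.
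\end{corollary}

\begin{remark}
The theorem contains no restriction on the characteristic or on the subfields of $\ff_q$. Subfields enter only through the set $\cQ$. If the arc is defined over $\ff_{q_0}\subset\ff_q$, then $A=\ff_{q_0}^D$ satisfies \eqref{eq:good}, and $\beta=1/[\ff_q:\ff_{q_0}]$.
\end{remark}

\section{The structure of a small trap}\label{sec:structure}
This section proves Proposition~\ref{prop:structure}. We keep its notation and hypotheses. The constant $c$ is chosen last, so that any quantity $O(\kappa)$ or $O(\sqrt{\kappa D})$ below is as small a fraction of $D$ as we need.

\subsection{Fibers and dense tuples}
For a set of small doubling, all the natural measures of the size of a fiber agree.

\begin{lemma}\label{le:flat}
Let $X$ be a finite subset of an abelian group with $|X+X|\leq K|X|$, let $U$ be uniform on $X$, and let $\pi$ be the quotient map by a subgroup $L$. Then $\HH(U\mid\pi U)$ and the logarithms of
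\[
\max_x|X\cap(x+L)|,\qquad|(X-X)\cap L|,\qquad|(3X-3X)\cap L|,\qquad|X|/|\pi X|
\]
differ from one another by at most $7\log K$.
\end{lemma}

\begin{proof}
We have $\log(|X|/|\pi X|)\leq\HH(U\mid\pi U)$. The entropy is at most the logarithm of the first displayed quantity, and the first three quantities are nondecreasing. Translate $(3X-3X)\cap L$ by one element of $X$ from each coset of $L$ that meets $X$. The translates are disjoint subsets of $4X-3X$. By Theorem~\ref{thm:pr}, the third quantity is therefore at most $K^7$ times the fourth.
\end{proof}

Call a random tuple $T\in B^i$ \emph{dense} if it takes each value with probability at most $q^{O(\kappa)}|B|^{-i}$. Subtuples of dense tuples are dense, as is the concatenation of two independent dense tuples. Conditioning on an event of probability at least $1/2$ also preserves density.

\begin{lemma}\label{le:dense}
Let $T$ be a dense tuple of length $i\leq2D$.
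\begin{enumerate}
\item For a subspace $L$ and an integer $t\geq1$,
\[
\Pr\big[L+\spn{T}\neq V\text{ and }\dim(L+\spn{T})\leq\dim L+i-t\big]\leq q^{O(\kappa)-\eps t/2}.
\]
In particular, if $\dim L+i\leq D$, then $\E\dim(L+\spn{T})\geq\dim L+i-O(\kappa)$.
\item Let $Z\in V^{N'}$ be independent of $T$ and take each value with probability at most $q^{t-N'D}$. With $\pi_T$ applied to each component,
\[
\E_T\HH(\pi_TZ)\geq N'(D-i)-\log\big(1+q^{t+O(\kappa)-\eps i/2}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A proper subspace contains fewer than $D$ points of $B$. In the event of Part 1, at least $t$ entries of $T$ lie in the proper subspace spanned by $L$ and the earlier entries. For a uniform tuple this has probability at most $\binom it(D/|B|)^t\leq q^{-\eps t/2}$. Density gives the stated bound, and summing the tail gives the expectation.

For Part 2, let $Z'$ be an independent copy of $Z$. For fixed $T$,
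\[
\Pr[\pi_TZ=\pi_TZ']\leq q^{-N'(D-i)}\sum_{\chi}|\E\chi(Z)|^2,
\]
where $\chi$ runs over the additive characters that are trivial on $\spn{T}^{N'}$. A nontrivial character has this property only if $T$ lies in a certain hyperplane, which has probability at most $q^{O(\kappa)-\eps i/2}$. By Parseval's identity, the sum over all characters is at most $q^t$. Entropy is at least minus the logarithm of the collision probability, so Jensen's inequality finishes the proof.
\end{proof}

Let $U$ be uniform on $A$. For a subspace $L$ put $\phi(L)=\HH(U\mid\pi_LU)$, and write $\phi(T)=\phi(\spn{T})$. Thus $\phi(0)=0$ and $\phi(V)=\beta D$. Adding one dimension to $L$ increases $\phi$ by an amount in $[0,1]$. Together with the submodularity of entropy, this gives
\begin{equation}\label{eq:super}
\phi(L)+\phi(L')\leq\phi(L+L')+\phi(L_0)+\dim(L\cap L')-\dim L_0\qquad(L_0\subset L\cap L').
\end{equation}
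From now on $R$ is a uniformly random $j$-set satisfying \eqref{eq:good}, listed in random order, and $R'$ is an independent copy. We write $R_{[i]}$ for the first $i$ entries of $R$ and put $f(i)=\E\phi(R_{[i]})$. The tuple $R$ is dense, so Lemmas~\ref{le:flat} and~\ref{le:dense} give
\begin{equation}\label{eq:R}
\phi(R)\geq\beta j-O(\kappa)\ \text{ always},\qquad\E\dim(\spn{R}\cap\spn{R'})=\E|R\cap R'|=O(\kappa).
\end{equation}

\begin{lemma}\label{le:linear}
The function $f$ is convex, and $f(i)=\beta i+O(\kappa)$ for $0\leq i\leq j$. For each $i\leq D$ there is a dense $i$-tuple $T_i$ with $\E\phi(T_i)\geq\beta i-O(\kappa)$. Every subspace $L$ satisfies
\begin{equation}\label{eq:upper}
\phi(L)\leq\beta\dim L+O(\kappa).
\end{equation}
\end{lemma}

\begin{proof}
Convexity follows from \eqref{eq:super}, since the entries of $R$ are linearly independent and exchangeable. Applying \eqref{eq:super} to $R$ and $R'$ and using \eqref{eq:R}, we get $f(j)=\beta j+O(\kappa)$.

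Next we bound $f(j/2)$ from below. Let $T=R_{[j/2]}$, and let $P_1,P_2,P_3$ be copies of the second half of $R$ that are conditionally independent given $T$. Two applications of \eqref{eq:super} with $L_0=\spn{T}$ give
\[
\sum_{i=1}^3\phi(T,P_i)\leq\beta D+2\phi(T)+D-\dim\spn{T,P_1,P_2,P_3}.
\]
With probability at least $1-1/D$, the value taken by $T$ has probability at least $|B|^{-j/2}/D$. Conditioned on this event, the $D$-tuple $(T,P_1,P_2,P_3)$ is dense. By Lemma~\ref{le:dense}, its expected codimension is therefore $O(\kappa)$. Hence $3f(j)\leq\beta D+2f(j/2)+O(\kappa)$, so $f(j/2)\geq\beta j/2-O(\kappa)$. With convexity and $f(0)=0$, this determines $f$ up to $O(\kappa)$ on $[0,j]$.

Take $T_i=R_{[i]}$ for $i\leq j$ and $T_i=(R,R'_{[i-j]})$ for $i>j$. The bound on $\E\phi(T_i)$ follows from \eqref{eq:super} and \eqref{eq:R}. Finally, given $L$, let $T=T_{D-\dim L}$. Then
\[
\phi(L)+\phi(T)\leq\beta D+\dim(L\cap\spn{T}),
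\]
and the last term has expectation $O(\kappa)$ by Lemma~\ref{le:dense}. This proves \eqref{eq:upper}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:structure}}
We first show that a few copies of $A$ map almost bijectively onto a few copies of $V$. This will let us transfer Part 2 of Lemma~\ref{le:dense} from $V$ to $A$.

By Dirichlet's approximation theorem there are integers $0\leq N'\leq N$ with $1\leq N\leq N_0$ such that
\[
\theta:=N\beta-N'\quad\text{satisfies}\quad|\theta|\leq1/N_0.
\]
Let $\bU$ be uniform on $A^N$. An $N'\times N$ matrix $\Lambda$ over $\ff_q$ defines a map $V^N\to V^{N'}$ that commutes with every $\pi_T$. The following lemma is proved in Appendix~\ref{app:hash}.

\begin{lemma}\label{le:hash}
Some $\Lambda$ satisfies $\HH(\Lambda\bU)\geq D\min\{N\beta,N'\}-O(\sqrt{\kappa D})$.
\end{lemma}

Fix such a $\Lambda$ and put $Y=\Lambda\bU$. The arc property improves the error term.

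\begin{lemma}\label{le:iso}
We have $\theta=O(\kappa/D)$, and $Y$ takes each value with probability at most $q^{O(\kappa)-N'D}$.
\end{lemma}

\begin{proof}
Let $\cK=(3A-3A)^N\cap\ker\Lambda$. Lemma~\ref{le:flat}, applied to $A^N$ and $\ker\Lambda$, gives
\begin{equation}\label{eq:Y}
\max_y\Pr[Y=y]\leq q^{-\HH(Y)+O(\kappa)},\qquad|\cK|\leq q^{N\beta D-\HH(Y)+O(\kappa)}.
\end{equation}
By Lemma~\ref{le:hash}, $\HH(Y)\geq N'D-2D/N_0$. Since $2D/N_0\leq\eps D/50$ and $\eps j/2=\eps D/4$, Part 2 of Lemma~\ref{le:dense} yields $\E_R\HH(\pi_RY)\geq N'j-1$. For fixed $R,R'$, data processing gives
\[
\II(\pi_RY;\pi_{R'}Y)\leq N\,\II(\pi_RU;\pi_{R'}U)=N\big(\beta D-\phi(R)-\phi(R')+\phi(R\cap R')\big),
\]
and the right side has expectation $O(\kappa)$ by \eqref{eq:R}. Therefore
\[
\HH(Y)\geq\E\big[\HH(\pi_RY)+\HH(\pi_{R'}Y)-\II(\pi_RY;\pi_{R'}Y)\big]\geq N'D-O(\kappa).
\]
With \eqref{eq:Y}, this proves the second assertion and shows that $|\cK|\leq q^{\theta D+O(\kappa)}$. As $\cK$ is nonempty, $\theta\geq-O(\kappa/D)$.

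For the upper bound on $\theta$, let $\cK_R=(A-A)^N\cap\spn{R}^N\cap\ker\Lambda$. Some coset of $\spn{R}$ contains at least $q^{\beta j-O(\kappa)}$ elements of $A$, and $\Lambda$ maps the $N$th power of this fiber into a coset of $\spn{R}^{N'}$. By the pigeonhole principle,
\[
|\cK_R|\geq q^{\theta j-O(\kappa)}.
\]
The \emph{support} of $z\in\spn{R}^N$ is the least $S\subset R$ with $z\in\spn{S}^N$. Any $2j$ points are independent, so $z$ has at most one expression in terms of $j$ or fewer points. In particular its support does not depend on $R$. A fixed set $S$ lies in $R$ with probability at most $q^{O(\kappa)-\eps|S|/2}$. Since $\theta D\leq\eps D/100$, the probability that some element of $\cK_R$ has a support larger than $j/3$ is at most
\[
|\cK|\,q^{O(\kappa)-\eps D/12}\leq1/10.
\]
We can thus choose values $R_1,R_2,R_3$ of $R$ for which this does not happen and whose pairwise intersections have size $O(\kappa)$.

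If $z_i\in\cK_{R_i}$, then $z_1+z_2+z_3$ lies in $\cK$ and is expressed by at most $j$ points. The sum therefore determines all coefficients of the $z_i$, except on the $O(\kappa)$ shared points. So $\prod_i|\cK_{R_i}|\leq q^{O(\kappa)}|\cK|$. This reads $3\theta j\leq2\theta j+O(\kappa)$, as required.
\end{proof}

Since $|\beta-N'/N|\leq|\theta|$, Part 1 of the proposition follows. For Part 2 we need more than estimates up to a factor $q^{O(\kappa)}$, because two large subsets of $A$ may lie in different cosets of a subgroup of small index. We remove this obstruction by passing to a subset.

\begin{lemma}\label{le:expand}
There are a constant $C$ and an integer $k=O(\ell)$ with the following property. Let $s$ be an integer with $C\kappa\leq s\leq j$, and put $\alpha_0=q^{-\eps s/4}$. Then there is $A_0\subset A$ with $|A_0|\geq q^{-O(\kappa)}|A|$ such that any two subsets of $A_0$, each of size at least $\alpha_0|A|$, contain points whose difference has weight at most $2ks$.
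\end{lemma}

\begin{proof}
Let $T=R_{[s]}$. Call $S\subset A$ \emph{large} if $|S|\geq\alpha_0|A|$, and let $U_S$ be uniform on $S$. Let $Y_S$ be defined like $Y$, with the first component of $\bU$ replaced by $U_S$. If $S$ is large, then $Y_S$ takes each value with probability at most $q^{\eps s/4+O(\kappa)-N'D}$. For $C$ large, Part 2 of Lemma~\ref{le:dense} gives
\[
N'(D-s)-1\leq\E\HH(\pi_TY_S)\leq\E\HH(\pi_TU_S)+(N-1)\E\HH(\pi_TU).
\]
Here and below, expectations are over $T$. We have $\E\HH(\pi_TU)=\beta(D-s)+O(\kappa)$ by Lemma~\ref{le:linear}, and $N'=N\beta+O(\kappa/D)$. So every large $S$ satisfies
\begin{equation}\label{eq:restore}
\E\HH(\pi_TU_S)\geq\E\HH(\pi_TU)-O(\kappa).
\end{equation}

Let $A_0$ maximize
\[
\Phi(S)=\E\HH(U_S\mid\pi_TU_S)-\tfrac12\log|S|=\tfrac12\log|S|-\E\HH(\pi_TU_S)
\]
over all large sets. Comparing $A_0$ with $A$ and using \eqref{eq:restore}, we get $|A_0|\geq q^{-O(\kappa)}|A|$.

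Now let $S\subset A_0$ be large, with $\alpha=|S|/|A_0|\leq1/2$. Then $A_0\setminus S$ is large too. Let $Z$ indicate whether $U_{A_0}\in S$. By the chain rule,
\[
\Phi(A_0)=\alpha\Phi(S)+(1-\alpha)\Phi(A_0\setminus S)+\E\HH(Z\mid\pi_TU_{A_0})-\tfrac12\HH(Z).
\]
Maximality therefore gives
\begin{equation}\label{eq:cut}
\E\HH(Z\mid\pi_TU_{A_0})\geq\tfrac12\HH(Z).
\end{equation}
Let $S^+$ be the set of points of $A_0$ that differ from a point of $S$ by a vector of weight at most $s$, and let $\alpha^+=|S^+|/|A_0|$. For each $T$, the set $A_0\cap(S+\spn{T})$ lies between $S$ and $S^+$, and membership in it is a function of $\pi_TU_{A_0}$. If its relative size is $x\alpha$, then conditioning on this membership leaves $Z$ with entropy $\alpha G(x)/\ln q$, where
\[
G(x)=x\ln x-(x-1)\ln(x-1).
\]
The function $G$ is continuous and increasing, with $G(1)=0$ and $G(x)\leq1+\ln x$. Since $\HH(Z)\geq\alpha\log(1/\alpha)$, inequality \eqref{eq:cut} implies
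\[
G(\alpha^+/\alpha)\geq\tfrac12\ln(1/\alpha).
\]
Consequently $\ln(1/\alpha^+)\leq\frac12\ln(1/\alpha)+1$, and $\alpha^+/\alpha$ exceeds an absolute constant greater than one. Initially $\ln(1/\alpha)\leq D\ln q\leq(\ln q)^2$. So $k=O(\ell)$ repetitions of $S\mapsto S^+$ enlarge any large set to more than half of $A_0$. Two sets enlarged in this way intersect.
\end{proof}

The last ingredient is the second moment computation of \cite{GGY,Chen}, carried out in $A_0$ in place of the whole space. Put $\gamma=\lceil\eps D/10\rceil$. Since $D\geq1/c$, we have $\gamma\leq\eps D/8$.

\begin{lemma}\label{le:second}
Let $A_0\subset A$ have size at least $q^{-O(\kappa)}|A|$. If $x,x'$ are independent and uniform in $A_0$, then $\wt(x-x')\leq D-\gamma$ with probability at least $q^{-O(\kappa)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:linear} and Markov's inequality, $\phi(T_{D-\gamma})\geq\beta(D-\gamma)-O(\kappa)$ with probability at least $1/2$. Let $T$ be $T_{D-\gamma}$ conditioned on this event. Then $T$ is dense, and $|\pi_TA|\leq q^{\beta\gamma+O(\kappa)}$ by Lemma~\ref{le:flat}. Put $W=\Pr_T[x-x'\in\spn{T}]$. The Cauchy--Schwarz inequality gives
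\[
\E W\geq q^{-\beta\gamma-O(\kappa)}.
\]
With $T'$ an independent copy of $T$, we have $\E W^2=\Pr[x-x'\in\spn{T}\cap\spn{T'}]$. By Lemma~\ref{le:dense} with $t=D-2\gamma\geq D/2$, the two tuples fail to span $V$ with probability at most $q^{O(\kappa)-\eps D/4}\leq q^{O(\kappa)-2\beta\gamma}$. If they span $V$, then $\spn{T}\cap\spn{T'}$ has dimension at most $D-2\gamma$. By \eqref{eq:upper} and Lemma~\ref{le:flat}, it then contains $x-x'$ with probability at most $q^{O(\kappa)-2\beta\gamma}$. Hence
\[
\Pr[W>0]\geq(\E W)^2/\E W^2\geq q^{-O(\kappa)}.
\]
Whenever $W>0$, the difference $x-x'$ has weight at most $D-\gamma$.
\end{proof}

\begin{proof}[Proof of Part 2 of Proposition~\ref{prop:structure}]
Put $s=\lfloor\gamma/(4k)\rfloor$. Since $\kappa\leq cD/\ell$, we have $s=\Omega(D/\ell)$, and $s$ exceeds any required constant multiple of $\kappa$. Take $\alpha_0$ and $A_0$ from Lemma~\ref{le:expand}. Call a vector \emph{heavy} if its weight exceeds $(1-\eps/20)D$, and note that $(1-\eps/20)D\geq D-\gamma+2ks$.

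By Lemma~\ref{le:second} and averaging, there is $A_1\subset A_0$ with $|A_1|\geq q^{-O(\kappa)}|A|$ such that each $x\in A_1$ has at least $q^{-O(\kappa)}|A|\geq\alpha_0|A|$ points $x'\in A_0$ with $\wt(x-x')\leq D-\gamma$. For such an $x$, fewer than $\alpha_0|A|$ points $x''\in A_0$ make $x-x''$ heavy. Otherwise Lemma~\ref{le:expand} would give $x'$ and $x''$ of the two kinds with $\wt(x'-x'')\leq2ks$, contradicting the triangle inequality.

Let $M=\lceil2|A+A|/|A_1|\rceil\leq q^{O(\kappa)}$. Let $\Omega$ consist of the heavy vectors that have at least $|A_1|/M$ representations as a difference of two elements of $A_1$. At most $\alpha_0|A||A_1|$ pairs in $A_1$ have a heavy difference, so
\[
|\Omega|\leq M\alpha_0|A|\leq q^{-cD/\ell}|A|.
\]
Finally, let $v_1,\ldots,v_M\in A$. The sets $v_i+A_1$ lie in $A+A$, so by the Cauchy--Schwarz inequality
\[
\sum_{i,i'}|(v_i+A_1)\cap(v_{i'}+A_1)|\geq\frac{M^2|A_1|^2}{|A+A|}\geq2M|A_1|.
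\]
The terms with $i=i'$ contribute $M|A_1|$. Hence some $i\neq i'$ gives an intersection of size at least $|A_1|/M$. Then $v_i-v_{i'}$ is either in $\Omega$ or not heavy.
\end{proof}

\section{Open problems}
We have shown that two local groups already rule out fields of polynomial size. The gap to the constructions in Table~\ref{tab:comp} is still very wide. We expect that $(m,d,d)$-configurations need fields of size $m^{\Omega(d)}$ when $m$ is large compared with $d$.

A more modest goal is an exponent that tends to infinity with $a$ and $d$ while both stay independent of $m$. The growth condition in Theorem~\ref{thm:main} comes from the $O(\ln\ln q)$ steps in Lemma~\ref{le:expand}. Our argument also needs many local parities in order to form the cores in Lemma~\ref{le:step}. It says nothing about $a=1$, where it remains open whether the exponent must grow with $h$.

\appendices
\section{Proof of Lemma~\ref{le:hash}}\label{app:hash}
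We choose a basis in which each coordinate of $U$ carries about $\beta$ units of entropy, and then hash one coordinate at a time. Write $x_+=\max\{x,0\}$.

\emph{Choosing the basis.} Let $p=\lceil\sqrt{\kappa D}\rceil<j$, write $R=(r_1,\ldots,r_j)$, and put $P=R_{[p]}$. For $p<i\leq j$ let $\delta_i=\phi(P,r_i)-\phi(P)$. For any set $I$ of such indices, \eqref{eq:super} and \eqref{eq:upper} give
\[
\sum_{i\in I}\delta_i\leq\phi(P,(r_i)_{i\in I})\leq\beta(p+|I|)+O(\kappa).
\]
Hence $\sum_i(\delta_i-\beta)_+=O(p)$. By Lemma~\ref{le:linear},
\[
\E\delta_i=f(p+1)-f(p)\geq f(p)/p\geq\beta-O(\kappa/p).
\]
It follows that $\E\sum_i(\beta-\delta_i)_+=O(p)$. Fix values of $R$ and $R'$ for each of which this sum is $O(p)$, and with $|R\cap R'|=O(\kappa)$. List the entries of $R$, then the entries of $R'$ outside $R$, and complete the list to a basis $b_1,\ldots,b_D$ of $V$.

Write $U=\sum_iU_ib_i$ and put
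\[
\Delta_i=\HH(U_i\mid U_{>i})=\phi(b_1,\ldots,b_i)-\phi(b_1,\ldots,b_{i-1}).
\]
If $b_i$ comes from a position after the $p$th in $R$ or $R'$, then $\Delta_i$ is at least the corresponding $\delta$, by \eqref{eq:super}. This covers all but $O(p)$ basis vectors, so
\begin{equation}\label{eq:delta}
\sum_i(\beta-\Delta_i)_+=O(\sqrt{\kappa D}).
\end{equation}

\emph{Concentration.} Let $X,X'$ be independent elements of $\ff_q$ with mass functions $\mu,\mu'$. For each $y$, the function $x\mapsto(\mu(x)+\mu'(y-x))/2$ is a mass function. Gibbs' inequality therefore bounds $\HH(X\mid X+X')$ by $\log2+\E\min\{-\log\mu(X),-\log\mu'(X')\}$. Equivalently,
\[
\HH(X+X')\geq\E\max\{-\log\mu(X),-\log\mu'(X')\}-\log2.
\]
Let $\iota_i$ be minus the logarithm of the conditional probability of the value of $U_i$ given $U_{>i}$, so that $\E\iota_i=\Delta_i$. Let $\iota_i'$ be the same quantity for an independent copy $U'$ of $U$. Since $D\log2\leq1$, we obtain
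\[
\sum_i\E\max\{\iota_i,\iota_i'\}\leq\sum_i\HH(U_i+U_i'\mid U_{>i},U'_{>i})+1\leq\HH(U+U')+1\leq\beta D+\kappa+1.
\]
As $\sum_i\Delta_i=\beta D$, this gives $\sum_i\E|\iota_i-\Delta_i|\leq\sum_i\E|\iota_i-\iota_i'|=O(\kappa)$. With \eqref{eq:delta},
\begin{equation}\label{eq:iota}
\sum_i\E(\beta-\iota_i)_+=O(\sqrt{\kappa D}).
\end{equation}

\emph{Hashing.} Choose $\Lambda$ uniformly at random. Let $X\in\ff_q^N$ have mass function $\mu$ and be independent of $\Lambda$. For fixed $x$, the average over $\Lambda$ of $\Pr_X[\Lambda X=\Lambda x]$ is at most $\mu(x)+q^{-N'}$. By Jensen's inequality,
\[
\HH(\Lambda X\mid\Lambda)\geq\E\min\{-\log\mu(X),N'\}-\log2.
\]
Let $\bU_i\in\ff_q^N$ collect the $i$th coordinates of the $N$ components of $\bU$, and let $\iota_i^{(1)},\ldots,\iota_i^{(N)}$ be the corresponding copies of $\iota_i$. Applying the last inequality conditionally on $\bU_{>i}$ and using \eqref{eq:iota}, we get
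\begin{align*}
\HH(\Lambda\bU\mid\Lambda)&\geq\sum_i\HH(\Lambda\bU_i\mid\bU_{>i},\Lambda)
\geq\sum_i\E\min\big\{\iota_i^{(1)}+\cdots+\iota_i^{(N)},N'\big\}-1\\
&\geq D\min\{N\beta,N'\}-O(\sqrt{\kappa D}).
\end{align*}
Some fixed $\Lambda$ does at least as well as this average.\qed

\end{document}
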